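# Learning mixtures of graphical models with unknown graphs in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract**

Heterogeneous categorical data are often described by a mixture of graphical models, each with its own unknown graph. Existing efficient estimators need rank or separation conditions, and their running time can be exponential in the number of components. We remove these conditions for models of bounded degree whose conditional probabilities are bounded away from zero. If a fraction $\alpha$ of the data follows a Markov random field on $p$ variables and the rest follows an arbitrary law, we compute at most $4/\alpha$ candidates, one of which has Euclidean error $O(\sqrt{\log(1/\alpha)})$. This holds at every temperature, takes time $p^{O(\log(1/\alpha))}$, and gives the optimal order of error. We then learn mixtures of $k$ Ising models in the uniqueness regime, Markov trees, or Bayesian networks with a given ordering, to total variation distance $\epsilon$ in time $p^{O(\log(k/\epsilon))}$. The logarithmic exponent matches the known statistical query barrier.

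*Key words:* Bayesian multinet; Density estimation; Ising model; List decoding; Mixture of trees; Pseudolikelihood.

## 1 Introduction

Populations often contain unobserved groups in which different variables interact. A natural model assigns a graphical model to each group, as in mixtures of trees (Meilă and Jordan (2000)) and Bayesian multinets (Geiger and Heckerman (1996)). Such mixtures are usually fitted by the EM algorithm, which can stop at a poor local maximum. The graphs are needed to identify the groups, while the groups are needed to estimate the graphs.

Let $x=(x_1,\ldots,x_p)\in[q]^p$ denote a record, where $[q]=\{1,\ldots,q\}$. We observe independent records from
$$P=\sum_{h=1}^k\nu_h\mu_h,\tag{1}$$
with unknown weights $\nu_h$ and unknown graphical models $\mu_h$. The components may overlap and need not be identifiable. We ask whether $P$ can be learned in time quasi-polynomial in $p$ and $k$. To our knowledge, this has been open even for trees and for Ising models at high temperature.

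A single tree or field of bounded degree can be learned efficiently (Chow and Liu (1968); Bresler et al. (2008)). For arbitrary mixtures of binary product distributions, Feldman et al. (2008) obtained an exponent of $p$ of order $k^3$, which Chen and Moitra (2019) reduced to order $k^2$. The closest work on components with edges is Anandkumar et al. (2012). Their method needs rank conditions and a variable that is isolated in every graph. Its cost is exponential in the size of separators in the union of the graphs, which can grow linearly with $k$. Sood and Shah (2026) treat two components with common interactions and a restricted sequence of labels. Koehler et al. (2024) sample from mixtures of rapidly mixing models once the conditional distributions of the mixture have been estimated.

A related literature considers corrupted data. Dimension-free error is attainable with a small fraction of outliers for Bayesian networks on a known graph (Cheng et al. (2018)) and for Ising models under Dobrushin's condition (Diakonikolas et al. (2021)). When most records are outliers, one must return a list of candidates (Charikar et al. (2017)). Lists with error polylogarithmic in $1/\alpha$ can be computed in quasi-polynomial time for Gaussian means (Diakonikolas et al. (2018); Kothari et al. (2018)). These methods use dimension-free moment bounds, which can fail for graphical models at low temperature.

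We propose to sweep through the coordinates while keeping a list of rough estimates. Each estimate is corrected by a nonnegative polynomial, fitted by concave maximization. The corrected model is then evaluated on $O(\log p)$ records, and its predictions determine a better graph and better parameters. This gives list decoding at every temperature, and a final concave maximization gives the density estimate.

Several ingredients come from earlier work. Bakshi et al. (2025) maintain a cover while sweeping through a quantum state, and Gatmiry et al. (2024) combine warm starts with local polynomials for Gaussian mixtures. Positive semidefinite models for nonnegative functions are studied by Marteau-Ferey et al. (2020); see also arXiv:2612.38154 for Gaussian mixtures. The fact that a log-optimal element of a convex set nearly dominates its competitors goes back to Bell and Cover (1980). We also use coding sets and pseudolikelihood (Besag (1974, 1975)), and random conditioning to weaken interactions (Dagan et al. (2021)).

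## 2 Model specification

### 2.1 Fields and networks

Fix $q\ge2$, $d\ge1$ and $0<b\le1/q$, and let $p\ge2$. Positive constants $c,C$ and those in $O(\cdot)$ depend only on $q,d,b$ and the parameter $\beta$ in Theorem 2. Running time counts arithmetic operations and draws from $P$.

A *kernel* for coordinate $j$ is a probability vector $a_j(\cdot\mid x)$ on $[q]$, with entries at least $b$, that depends on at most $d$ coordinates of $x$ and not on $x_j$. A *system* on $I\subseteq[p]$ is a family of kernels $a=(a_j)_{j\in I}$. It is *ordered* if each $a_j$ depends only on coordinates before $j$. With $|\cdot|$ the maximum norm, let
$$\|a_j-a_j'\|=\max_x|a_j(\cdot\mid x)-a_j'(\cdot\mid x)|,\qquad \|a-a'\|^2=\sum_{j\in I}\|a_j-a_j'\|^2 .$$

A positive pmf $\mu$ is a *field* with system $\psi$ if $\mu(x_j\mid x_{-j})=\psi_j(x_j\mid x)$ for all $j$. It is a *network* with system $\psi$ if $\psi$ is ordered and $\mu(x)=\prod_j\psi_j(x_j\mid x)$. In both cases, any assignment of values to $l$ coordinates has probability at least $b^l$.

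For a field, let $w_{ij}$ be the largest absolute log odds ratio in a $2\times2$ subtable of the law of $(x_i,x_j)$ given the other coordinates. It can be computed from either $\psi_i$ or $\psi_j$. Changing $x_i$ changes each entry of $\log\psi_j$, and hence of $\psi_j$, by at most $w_{ij}$. The *graph* of $\mu$ consists of the pairs with $w_{ij}>0$, and $\psi_j$ depends exactly on the neighbors of $j$.

Examples of fields are the Ising models
$$\mu(x)\propto\exp\Big(\sum_j\theta_jx_j+\sum_{i<j}J_{ij}x_ix_j\Big),\qquad x\in\{-1,1\}^p,$$
with degree at most $d$ and bounded parameters. For these, our distance is equivalent to the Euclidean distance between the vectors $(\theta,J)$. The definition of a field imposes no decay of correlations and allows higher-order interactions.

### 2.2 Recovery of components and mixtures

Let $0<\alpha\le1/2$ and $\delta_0=b^{2d}/4$. We first allow $P$ to be any pmf such that, for some set $G$,
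$$P(x)\ge\alpha\mu(x)\ \text{ for } x\in G,\qquad \mu(G)\ge1-\delta_0 .\tag{2}$$
This holds whenever $\mu$ has weight at least $\alpha$ in a mixture with an arbitrary law.

**Theorem 1.** *There is an algorithm with running time $p^{O(\log(1/\alpha))}$ that returns at most $4/\alpha$ systems and has the following property. For each field $\mu$ satisfying (2), with probability at least $1-\alpha/50$ some returned system $a$ satisfies*
$$\|a-\psi\|^2\le C\log(1/\alpha).$$
*The same holds for networks, with a list of $p^{O(\log(1/\alpha))}$ ordered systems.*

The error is summed over all $p$ coordinates but does not depend on $p$. This allows clustering at a separation that is also free of the dimension.

**Corollary 1.** *Suppose the components in (1) are fields with weights at least $\alpha$, and their systems are at least $C\sqrt{\log(1/\alpha)}$ apart. In time $p^{O(\log(1/\alpha))}$, and with probability at least $0.9$, one obtains a rule that decides whether two new records come from the same component with error probability at most $2\alpha$.*

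The proofs are in Appendix E. Density estimation needs neither separation nor a lower bound on the weights.

**Theorem 2.** *Fix $\beta$ with $(d-1)\tanh\beta<1$. Suppose each component in (1) is*

*(a) an Ising field with all $|J_{ij}|\le\beta$, or*

*(b) a field whose graph is a forest, or*

*(c) a network.*

*Given $k$ and $0<\epsilon\le1/2$, one can compute in time $p^{O(\log(k/\epsilon))}$ a pmf $\hat P$ with $d_{TV}(\hat P,P)\le\epsilon$, with probability at least $0.9$. On this event, $\hat P$ can be sampled, and evaluated to relative error $\epsilon$, in expected time of the same order.*

The graphs are unknown and may all differ. Case (a) extends to the tree uniqueness threshold, while (b) and (c) have no temperature restriction. Section 4 derives Theorem 2 from Theorem 1.

## 3 Algorithm for list decoding

For a system $a$ on $I$, define
$$\ell_a(x)=\sum_{j\in I}\log a_j(x_j\mid x),\qquad K_a(x)=\sum_{j\in I}KL\{\psi_j(\cdot\mid x)\,\|\,a_j(\cdot\mid x)\},$$
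and $Z_a=\ell_a-\ell_\psi+K_a$, with $\psi$ restricted to $I$. When $\mu$ is a network, all systems are taken to be ordered.

**Lemma 1.** *Let $\mu$ be a field or a network and $\Delta=\|a-\psi\|$. Then $K_a\le C\Delta^2$, and $E_\mu e^{tZ_a}\le e^{Ct^2\Delta^2}$ for all real $t$. Hence $E_\mu e^{t|\ell_a-\ell_\psi|}\le2e^{C(t+t^2)\Delta^2}$ for $t\ge0$.*

The next lemma describes the optimization step. Write $\langle M,V\rangle=\operatorname{tr}(MV)$.

**Lemma 2.** *Let $V,W$ be random positive semidefinite $N\times N$ matrices that can be sampled and have trace at most $B$, where $B\ge1$. Let $0<\eta,\gamma<1$. In time polynomial in $N,B,1/\eta,\log(1/\gamma)$ one can find $\hat M\succeq0$ with $\operatorname{tr}\hat M\le4B/\eta$ such that, with probability at least $1-\gamma$, we have $\langle\hat M,EW\rangle\le1$ and*
$$E\log\Big\{1-s+s\,\frac{1+\langle M,V\rangle}{1+\langle\hat M,V\rangle}\Big\}\le\eta\tag{3}$$
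*for all $s\in[0,1]$ and all $M\succeq0$ with $\langle M,EW\rangle\le1$ and $\operatorname{tr}M\le B$.*

The proofs are in Appendices A and B.

Call $f$ a *local sum* if it is a sum of $O(p)$ functions, each bounded by $O(1)$ and depending on at most $d+1$ coordinates. Let $\pi_T(y)=\sum_{l<T}(y/2)^l/l!$. Taylor's theorem and $|y|^T/T!\le e^{|y|}$ give
$$\{\pi_T(y)-e^{y/2}\}^2\le4^{-T}e^{3|y|}.\tag{4}$$
Let $\phi(x)$ be the vector of indicators of all assignments to at most $(d+1)T$ coordinates, including the empty assignment. Its length is $p^{O(T)}$. A product of assignment indicators is another such indicator or zero. Thus, for every local sum $f$,
$$\pi_T(f)=\xi^\top\phi\quad\text{with}\quad\|\xi\|_1\le p^{O(T)}.\tag{5}$$

Take $m=\lceil C\log p\rceil$. The parameters $R,L,T,\eta$ are chosen in Lemma 4 and Appendix E. Start with a list $\mathcal L_0$ containing the empty system. For $i=1,\ldots,p$, form a list $\mathcal L_i$ of systems on $I=[i]$ by running the following steps $R$ times, always with fresh records.

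1. Append the uniform kernel for coordinate $i$ to each member of $\mathcal L_{i-1}$. Draw $m$ records and select the system $a$ with the largest sum of $\ell_a$ over them.

2. For fields, join each $j\in I$ to the members of $I$ on which $a_j$ depends. Every subgraph has average degree at most $2d$, so color this graph properly with $2d+1$ colors. Give each $j$ an independent uniform label in $[L]$. A *block* $A$ consists of the coordinates with a given color and label, and its *context* is $z=x_{[p]\setminus A}$. For networks, use the single block $A=I$ with empty context.

3. For each block, put $Q(x_A\mid z)=\prod_{j\in A}a_j(x_j\mid x)$ and form $\phi$ from $(x_A,z)$. Let $V=\phi\phi^\top$ for a record from $P$. Define $W$ in the same way, after redrawing $x_A$ from $Q(\cdot\mid z)$. Apply Lemma 2 with $B=p^{O(T)}$ and set
$$F=1+\phi^\top\hat M\phi,\qquad S(z)=E_Q(F\mid z),\qquad\hat\mu(x_A\mid z)=Q(x_A\mid z)F/S(z).$$
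Let $\hat\psi_j(\cdot\mid x)$ be the law of $x_j$ under $\hat\mu$, given $z$ and the earlier coordinates of $A$.

4. Draw records $x^1,\ldots,x^m$. For each $j\in I$, search a $1/p$-net of all kernels for a minimizer $a'_j$ of
$$\sum_{s=1}^m|a'_j(\cdot\mid x^s)-\hat\psi_j(\cdot\mid x^s)|^2,$$
with the predictions computed to accuracy $1/p$. Add $a'$ to $\mathcal L_i$.

The net has $p^{O(1)}$ members. In the next two lemmas, $\mu$ satisfies (2).

**Lemma 3.** *Suppose the selection in step 1 is among at most $R$ systems, one of which is within squared distance $D$ of $\psi$. With probability at least $\alpha^{2m}/2$,*
$$\|a-\psi\|^2\le C_1(D+1+m^{-1}\log R).$$

**Lemma 4.** *Suppose $\|a-\psi\|^2\le D$, where $D\ge1$. Take $\delta=\delta_0/\{5(2d+1)L\}$, $\eta=\alpha\delta$ and $T=\lceil C\{D+\log(1/\eta)\}\rceil$. Steps 2–4 take time $p^{O(T)}$, and with probability at least $\alpha^{2m}/2$,*
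$$\|a'-\psi\|^2\le C_2\{D/L+L\log(L/\alpha)\}.$$

The constants $C_1,C_2$ do not depend on $D$ or $L$. A large constant $L$ therefore offsets the loss from selection, and errors do not accumulate during the sweep. The proofs are in Appendices C and D.

## 4 Estimation of mixtures

Put $\kappa=\epsilon^2/16$ and $\alpha=\kappa/k$. Say that a pmf $Q$ *covers* $\mu$ if some local sum $f$ satisfies
$$\|Qe^f-\mu\|_1\le\kappa,\qquad E_Qe^{3|f|}\le\alpha^{-C}.\tag{6}$$

**Lemma 5.** *Under the assumptions of Theorem 2, one can compute in time $p^{O(\log(1/\alpha))}$ a list of positive pmfs that can each be evaluated and sampled in time polynomial in $p/\alpha$. With probability at least $0.96$, every component with $\nu_h\ge\alpha$ is covered by a member of the list.*

For networks this follows directly from Theorem 1 and Lemma 1. Ising models need an additional concentration inequality. Forests need two sweeps, because small errors in their full conditionals can produce large errors in their joint law. The first sweep finds an approximate tree and the second estimates its transition probabilities. The proof is in Appendix F.

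**Lemma 6.** *Given a list with this covering property, one can compute in time $p^{O(\log(1/\alpha))}$ a pmf $\hat P$ that satisfies the conclusions of Theorem 2 with probability at least $0.99$.*

The proof is in Appendix G. Lemmas 5 and 6 together prove Theorem 2.

## 5 Sharpness of the bounds

Both examples below have independent binary coordinates within each component, with $b=1/4$.

We first consider the error in Theorem 1. Let $\alpha\le1/32$ and $s^2=\log(1/\alpha)/6$. For large $p$, choose $\lceil\alpha^{-2}\rceil$ sign vectors $v$ at pairwise Hamming distance at least $p/4$. Let $\mu_v$ be the product law with mean $sv/\sqrt p$. The corresponding systems are at least $s/2$ apart. Since $E_{\mu_v}(2^p\mu_v)^3\le e^{6s^2}=1/\alpha$, Markov's inequality gives
$$\sum_x\max_v\mu_v(x)\le\frac1{2\alpha}+\lceil\alpha^{-2}\rceil\frac{(2\alpha)^3}{\alpha}\le\frac1\alpha .$$
Thus $P\propto\max_v\mu_v$ satisfies $P\ge\alpha\mu_v$ for every $v$. A list of size $4/\alpha$ can be at distance less than $s/4$ from at most one eighth of these models. The order $\sqrt{\log(1/\alpha)}$ is therefore necessary.

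For the exponent, we recall the standard parity obstruction (Blum et al. (1994); Chen and Moitra (2019)). Let $U\subseteq[p]$ have size $s\le\sqrt p$. Mix equally the product laws with means $v_j/2$ on $U$ and zero elsewhere, over the $k=2^{s-1}$ sign vectors with $\prod_{j\in U}v_j=1$. The mixture is
$$P_U(x)=2^{-p}\Big(1+2^{-s}\prod_{j\in U}x_j\Big).$$
An estimate with $\epsilon<1/(8k)$ determines $U$. By Parseval's identity, a statistical query of tolerance $\tau$ separates at most $\tau^{-2}$ of these laws from the uniform law. Hence the number of queries or $1/\tau$ must be $p^{\Omega(\log k)}$. This matches Theorem 2 for $\epsilon$ of order $1/k$, although it is a lower bound only for statistical query algorithms.

## 6 Discussion

We have shown that unknown and different graphs can be handled with an exponent logarithmic in the number of components, without rank or separation conditions. Bounded degree and the lower bound $b$ are essential to the proof, since they ensure that $O(\log p)$ records display every local configuration. The constants depend on these parameters and have not been optimized. The estimate $\hat P$ is in general not a mixture of $k$ graphical models.

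For general fields at low temperature we obtain list decoding and clustering, but not estimation in total variation. Beyond the uniqueness threshold, approximating the normalizing constant of even a given antiferromagnetic Ising model is intractable unless NP = RP (Sly and Sun (2014)). An extension to that regime would need a different final step.

## Appendix A. Proof of Lemma 1

Throughout the appendices, $e_j=\|a_j-\psi_j\|$. The $j$th term of $K_a$ is at most $qe_j^2/b$. The $j$th term of $Z_a$ has mean zero when $x_j\sim\psi_j(\cdot\mid x)$, and its range as $x_j$ varies has length at most $2e_j/b$. For a network, apply the Azuma–Hoeffding inequality.

For a field, join $j\in I$ to the members of $I$ on which $a_j$ or $\psi_j$ depends. Every subgraph has average degree at most $4d$, so there is a proper coloring with $4d+1$ colors. Given the coordinates outside a color class, those inside are independent with laws $\psi_j$. The corresponding terms of $Z_a$ are then independent and centered. Apply Hoeffding's lemma within classes and Hölder's inequality across classes. The last assertion follows from $|\ell_a-\ell_\psi|\le|Z_a|+K_a$. ∎

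## Appendix B. Proof of Lemma 2

Let $\sigma=\eta/(4B)$. Estimate $EW$ by a sample mean to operator norm error $\sigma$, with failure probability $\gamma/2$, and add $\sigma\,\mathrm{Id}$. The resulting matrix $H$ satisfies $H\succeq\sigma\,\mathrm{Id}$ and $EW\preceq H\preceq EW+2\sigma\,\mathrm{Id}$.

Maximize the concave function $E\log(1+\langle M,V\rangle)$ over
$$\mathcal K=\{M\succeq0:\langle M,H\rangle\le1\}.$$
In the variable $H^{1/2}MH^{1/2}$, the domain is the set of positive semidefinite matrices of trace at most one, and stochastic gradients have Frobenius norm at most $B/\sigma$. After $n$ steps, averaged projected stochastic gradient ascent has error $O\{(B/\sigma)\sqrt{\log(2/\gamma)/n}\}$ with probability $1-\gamma/2$ (Nemirovski et al. (2009)). Let $\hat M\in\mathcal K$ have error at most $\eta/2$.

For $M$ as in the lemma, $\langle M,H\rangle\le1+\eta/2$. Hence $\{(1-s)\hat M+sM\}/(1+\eta/2)\in\mathcal K$. The division lowers the objective by at most $\eta/2$, which gives (3). ∎

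## Appendix C. Proof of Lemma 3

Call $x^1,\ldots,x^m$ *balanced* if every assignment to at most $2d$ coordinates occurs in at least $b^{2d}m/4$ of the records. For a balanced tuple and any kernel $a_j$,
$$\frac1m\sum_s|a_j(\cdot\mid x^s)-\psi_j(\cdot\mid x^s)|^2\ge\frac{b^{2d}}4\|a_j-\psi_j\|^2.\tag{7}$$
Let $G'\subseteq G$ have $\mu(G')\ge1-2\delta_0$. Under $\mu(\cdot\mid G')$, each such assignment has probability at least $b^{2d}/2$. By Chernoff's bound, $m$ draws are unbalanced with probability at most $(pq+1)^{2d}e^{-b^{2d}m/16}\le1/4$. Also $P\ge\alpha^2\mu(\cdot\mid G')$, so
$$P^{\otimes m}\ge\alpha^{2m}\mu(\cdot\mid G')^{\otimes m}.\tag{8}$$

Let bars denote averages over the tuple and put $u=1+m^{-1}\log R$. By Lemma 1, under $\mu^{\otimes m}$ all candidates satisfy $|\bar Z_a|\le C\sqrt u\,\|a-\psi\|$, except with probability $2Re^{-4mu}\le2^{-m}/4$. Under $\mu(\cdot\mid G)^{\otimes m}$ the exceptional probability is at most $1/4$. By (8), these bounds and balance hold together with $P^{\otimes m}$-probability at least $\alpha^{2m}/2$.

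Let $a^0$ be a candidate with $\|a^0-\psi\|^2\le D$. The selected system has $\bar\ell_a\ge\bar\ell_{a^0}$. Pinsker's inequality and (7) give
$$c\|a-\psi\|^2\le\bar K_a\le\bar K_{a^0}+\bar Z_a-\bar Z_{a^0}\le CD+C\sqrt u\,(\|a-\psi\|+\sqrt D).$$
Solving this quadratic inequality proves the lemma. ∎

## Appendix D. Proof of Lemma 4

*Removing interactions within blocks.* For a field and $j\in A$, let $\tilde\psi_j$ be $\psi_j$ with its arguments in $A$ set to 1. Since $a_j$ does not depend on $x_A$,
$$\|\tilde\psi_j-a_j\|\le e_j,\qquad\tau_j:=\|\tilde\psi_j-\psi_j\|\le2e_j .$$
Moreover $\tau_j=0$ unless a true neighbor of $j$ has the same label, which has probability at most $d/L$. With probability at least $3/4$, therefore,
$$\sum_{j\in I}\tau_j^2\le16dD/L.\tag{9}$$
For a network, take $\tilde\psi=\psi$ and $\tau_j=0$. Assume from now on that (9) holds and that all calls to Lemma 2 succeed. We make their total failure probability at most $0.01$.

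Fix a block $A$. Put $\tau_A^2=\sum_{j\in A}\tau_j^2\le4D$ and $\tilde\mu(x_A\mid z)=\prod_{j\in A}\tilde\psi_j(x_j\mid x)$. All ratios below are of conditional pmfs of $x_A$ given $z$. For a field, $\tilde\mu(\cdot\mid z)$ is a product law. The function $g=\log(\mu/\tilde\mu)$ has nonpositive mean under it, and changing $x_j$ changes $g$ by at most $2\tau_j/b$. The bounded differences inequality yields
$$E_\mu(\mu/\tilde\mu\mid z)=E_{\tilde\mu}(e^{2g}\mid z)\le e^{C\tau_A^2}.\tag{10}$$
For a network, (10) is trivial.

*A polynomial competitor.* The function $f=\log(\tilde\mu/Q)$ is a local sum. For every $z$, both $Q$ and $\tilde\mu$ are networks on $A$, within squared distance $D$. Put $u=\pi_T(f)/2$. Lemma 1 and (4) give
$$E_Q\{(2u-e^{f/2})^2\mid z\}\le\varepsilon_T:=2\cdot4^{-T}e^{CD}\le1 .$$
As $E_Q(e^f\mid z)=1$, it follows that $E_Q(u^2\mid z)\le1$ for every $z$, including contexts produced by outliers. By (5), $u^2=\langle M,V\rangle$ for a matrix $M$ allowed in (3).

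On the event $\{u^2<e^f/16\}$ we have $e^f\le4(2u-e^{f/2})^2$. This event therefore has $\tilde\mu(\cdot\mid z)$-probability at most $4\varepsilon_T$. By the Cauchy–Schwarz inequality, (10) and the choice of $T$,
$$\mu(u^2<e^f/16)\le(4\varepsilon_Te^{CD})^{1/2}\le\delta.\tag{11}$$

*A lower bound on the fitted density.* Let $Y=(1+u^2)/F$ and take $s=\eta$ in (3). The integrand $\log(1-\eta+\eta Y)$ is always at least $-2\eta$, and it is at least 3 when $Y\ge e^3/\eta$. Hence $P(Y\ge e^3/\eta)\le\eta$. Since $E_PS\le2$, also $P(S>2/\eta)\le\eta$.

By (2), each of these two events meets $G$ in a set of $\mu$-probability at most $\eta/\alpha=\delta$. Outside them and the event in (11),
$$\hat\mu/\tilde\mu=Fe^{-f}/S\ge c\eta^2.\tag{12}$$

*From densities to predictions.* We use the standard Hellinger process construction (Jacod and Shiryaev (2003)). Let
$$\rho_j(x)=\sum_{v\in[q]}\{\hat\psi_j(v\mid x)\tilde\psi_j(v\mid x)\}^{1/2}.$$
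Both vectors depend only on $z$ and the earlier coordinates of $A$. Thus $\zeta=(\hat\mu\tilde\mu)^{1/2}/\prod_{j\in A}\rho_j$ is a conditional pmf, and $E_\mu(\zeta/\mu)=1$. By Markov's inequality and (10), we have $\zeta/\mu\le1/\delta$ and $\mu/\tilde\mu\le e^{C\tau_A^2}/\delta$ outside two further events of $\mu$-probability at most $\delta$ each. Outside all five events, (12) gives
$$\prod_{j\in A}\rho_j^{-1}=\frac\zeta\mu\cdot\frac\mu{\tilde\mu}\cdot\Big(\frac{\tilde\mu}{\hat\mu}\Big)^{1/2}\le\frac{Ce^{C\tau_A^2}}{\delta^2\eta}.$$
Also $-\log\rho_j\ge1-\rho_j\ge|\hat\psi_j(\cdot\mid x)-\tilde\psi_j(\cdot\mid x)|^2/2$.

Remove from $G$ the five events for each of the at most $(2d+1)L$ blocks. The remaining set $G'$ has $\mu(G')\ge1-2\delta_0$. Summing over blocks and using (9), we obtain for all $x\in G'$
$$\sum_{j\in I}|\hat\psi_j(\cdot\mid x)-\psi_j(\cdot\mid x)|^2\le C\{D/L+L\log(L/\alpha)\}.\tag{13}$$

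*Recovering the kernels.* By Appendix C, the tuple in step 4 is balanced and lies in $G'$ with probability at least $3\alpha^{2m}/4$. Let $\|\cdot\|_m$ denote the root mean square of $|\cdot|$ over the tuple. Comparing the minimizer with the net point nearest to $\psi_j$ gives
$$\|a'_j-\psi_j\|_m\le2\|\hat\psi_j-\psi_j\|_m+3/p .$$
Now (7) and (13) give the stated error.

Finally, $\hat\psi_j(v\mid x)$ is proportional to $a_j(v\mid x)$ times the $Q$-mean of $F$ given $z$, the earlier coordinates of $A$ and $x_j=v$. Since $1\le F\le p^{O(T)}$, forward simulation computes all predictions to accuracy $1/p$ in time $p^{O(T)}$, with failure probability $0.01$. The total success probability is at least $(3/4)^2(0.99)^2\alpha^{2m}\ge\alpha^{2m}/2$. ∎

## Appendix E. Proof of Theorem 1 and Corollary 1

*The sweep.* Put $\lambda=\log(1/\alpha)$, $L=\lceil2C_1C_2\rceil$ and $R=\lceil4\alpha^{-4m}\log(100p/\alpha)\rceil$. Then $m^{-1}\log R\le C\lambda$.

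Suppose $\mathcal L_{i-1}$ contains a system with squared error at most $D_*$. Appending a kernel adds at most 1. Apply Lemma 3, and then Lemma 4 with $D=C_1(D_*+2+m^{-1}\log R)$, taking $C_1\ge1$. Each run produces, with probability at least $\alpha^{4m}/4$, a system with squared error at most $D_*/2+C_3\lambda$. Here $C_3$ does not depend on $D_*$.

Choose $D_*=2C_3\lambda$. All $R$ runs fail with probability at most $\alpha/(100p)$. By induction, $\mathcal L_p$ contains a system with squared error at most $D_*$, except with probability $\alpha/100$. Since $T=O(\lambda)$ and $R=p^{O(\lambda)}$, the time is $p^{O(\lambda)}$. This proves the theorem for networks. For fields, it remains to shorten the list.

*A tail bound.* In every candidate, set to 1 each argument $x_i$ of $a_j$ for which $a_i$ does not depend on $x_j$, making these changes simultaneously. Each coordinate now affects at most $d$ kernels. For every argument removed, $w_{ij}\le4e_i/b$. The new error at $j$ is therefore at most $e_j+(4/b)\sum_{i:w_{ij}>0}e_i$, and the total error grows by at most a constant factor. Below, $a$ and $e_j$ refer to the modified candidates, and $\Delta=\|a-\psi\|$.

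The $j$th term of $K_a$ depends on a set $U_j$ of at most $2d$ coordinates. It is at least $2e_j^2$ for some assignment to $U_j$, and that assignment has probability at least $b^{2d}$ given all other coordinates. Each $U_j$ meets at most $4d^2$ of the other sets. A greedy choice gives an index set $\mathcal J$ with disjoint $U_j$ and $\sum_{j\in\mathcal J}e_j^2\ge c\Delta^2$. Successive conditioning yields
$$E_\mu e^{-K_a}\le\prod_{j\in\mathcal J}\{1-b^{2d}(1-e^{-2e_j^2})\}\le e^{-c\Delta^2}.$$
For a small constant $0<t\le1/2$, Lemma 1 and the Cauchy–Schwarz and Jensen inequalities give
$$E_\mu e^{t(\ell_a-\ell_\psi)}\le(E_\mu e^{2tZ_a})^{1/2}(E_\mu e^{-K_a})^t\le e^{-c\Delta^2}.$$
For any system $a^0$, apply Markov's inequality to $e^{t(\ell_a-\ell_{a^0})/2}$, followed by Cauchy–Schwarz and Lemma 1. This gives
$$\mu(\ell_a\ge\ell_{a^0})\le2\exp(C\|a^0-\psi\|^2-c\|a-\psi\|^2).\tag{14}$$

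*Shortening the list.* We use a packing argument of the kind in Diakonikolas et al. (2018). Let $a^0$ be a candidate with squared error $O(\lambda)$. Choose $r=C\sqrt\lambda$ so that (14) is at most $\alpha/200$ whenever $\|a-a^0\|>r$.

Draw $\lceil C\alpha^{-4}\log(R/\alpha)\rceil$ new records. Call a candidate $a$ *supported* if these records admit weights $\omega\in[0,1]$ such that
$$\bar\omega\ge\alpha/2,\qquad\overline{\omega1(\ell_{a'}\ge\ell_a)}\le\alpha^2/100\quad\text{for all candidates }a'\text{ with }\|a'-a\|>r.$$
This is a linear feasibility problem. For $a^0$, the weights $\omega=\alpha\mu1_G/P$ make the two expectations at least $3\alpha/4$ and at most $\alpha^2/200$. By Hoeffding's inequality, $a^0$ is supported except with probability $\alpha/100$.

Return a maximal set of supported candidates with pairwise distances greater than $r$. One of them is within $r$ of $a^0$. The weights of two returned candidates satisfy $\overline{\min(\omega,\omega')}\le\alpha^2/50$, since at every record one pseudolikelihood is at least the other. If there were $l=\lceil4/\alpha\rceil\le5/\alpha$ returned candidates, the pointwise maximum of their weights would have average at least
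$$l\alpha/2-\binom l2\alpha^2/50\ge2-1/4>1 .$$
This is impossible, which proves Theorem 1.

*Clustering.* There are at most $1/\alpha$ components, so with probability at least $0.98$ the list is accurate for all of them. Assign a record to the member with the largest $\ell_a$. By (14) and a union bound, for a suitable $r'=C\sqrt\lambda$ this member is within $r'$ of the record's component with probability at least $1-\alpha$. Group two records together when their members are within $2r'$. If the components are more than $4r'$ apart, the decision is correct with probability at least $1-2\alpha$. ∎

## Appendix F. Proof of Lemma 5

We run the following three constructions, the second only if $q=2$, and pool their outputs. Fix a component $\mu$ of weight at least $\alpha$, and let $\lambda=\log(1/\alpha)$.

*Networks.* Theorem 1 gives a network $Q$ within squared distance $C\lambda$ of $\mu$. Lemma 1, applied under $Q$, gives (6) with $f=\log(\mu/Q)$.

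*Ising models.* For each system from Theorem 1, let $\theta'_j$ and $B_{ji}$ be the constant and linear Fourier coefficients of $\frac12\log\{a_j(1\mid x)/a_j(-1\mid x)\}$. Let $J'_{ij}$ be whichever of $B_{ij},B_{ji}$ has smaller absolute value, clipped to $[-\beta,\beta]$. This defines an Ising model $Q'$ of degree at most $d$ with bounded parameters. For an accurate system, Parseval's identity gives
$$\|\theta'-\theta\|_2^2+\|J'-J\|_2^2\le C\lambda .$$

We need a concentration bound of a known type (Chazottes et al. (2007)), and include the argument. Suppose flipping $x_j$ changes a function $g$ by at most $s_j$. Let $\Gamma_{ij}$ be the sum of $(\tanh\beta)^{\text{length}}$ over self-avoiding paths from $i$ to $j$ in the graph of $Q'$, including paths of length zero. For arbitrary external fields, and with any other coordinates held fixed,
$$|E(g\mid x_i=1)-E(g\mid x_i=-1)|\le(\Gamma s)_i.\tag{15}$$
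Indeed, flipping $x_i$ changes $g$ by at most $s_i$ and changes the external fields at the neighbors of $i$. Change these fields one at a time. The change at $l$ moves $\Pr(x_l=1)$ by at most $\tanh\beta$ and preserves the law of the other coordinates given $x_l$. It contributes at most $\tanh\beta$ times the analogous difference at $l$ in the graph without $i$. Induction on the number of free coordinates proves (15).

The matrix $\Gamma$ is symmetric, and its row sums are $O(1)$ because $(d-1)\tanh\beta<1$. The Azuma–Hoeffding inequality for the Doob martingale now gives
$$E_{Q'}e^{t(g-E_{Q'}g)}\le e^{Ct^2\|s\|_2^2}.$$
Take $g$ to be the difference between the exponents of $\mu$ and $Q'$. Both graphs have degree at most $d$, so $\|s\|_2^2\le C\lambda$. The local sum $f=\log(\mu/Q')=g-\log E_{Q'}e^g$ differs from $g-E_{Q'}g$ by at most $C\lambda$. Hence $E_{Q'}e^{3|f|}\le\alpha^{-C}$.

For Ising models of degree at most $d$ with $|J'_{ij}|\le\beta$, $(d-1)\tanh\beta<1$ and arbitrary external fields, conditional marginals can be computed deterministically to error $\gamma$ in time polynomial in $p/\gamma$ (Weitz (2006); Zhang et al. (2009)). The conditional marginals of $Q'$ are bounded away from zero. Multiplying successive approximations gives a pmf $Q$ that can be evaluated and sampled, with $|Q/Q'-1|\le\kappa$. It satisfies (6).

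*Forests.* Let $\mathcal T$ be the graph of $\mu$. For each system from Theorem 1 and each $i<j$, compute $w'_{ij}$ from $a_i$ by the formula that gives $w_{ij}$ from $\psi_i$. Then $|w'_{ij}-w_{ij}|\le4e_i/b$, and for each $i$ at most $2d$ of these differences are nonzero. For an accurate system, $\|w'-w\|_2^2\le C\lambda$.

Let $\hat{\mathcal T}$ be a maximum spanning tree for the weights $(w'_{ij})^2$. The norm of $w'$ outside $\hat{\mathcal T}$ is at most its norm outside $\mathcal T$, which is at most $\|w'-w\|_2$. Thus
$$\sum_{\{i,j\}\notin\hat{\mathcal T}}w_{ij}^2\le4\|w'-w\|_2^2\le C\lambda.\tag{16}$$

Root $\mathcal T$ and write $\mu$ as a product of root laws and transition kernels. Their entries are at least $b$. The odds ratios of the kernel on edge $\{i,j\}$ are those defining $w_{ij}$, so its rows differ by at most $w_{ij}$. Obtain $\mu'$ by setting the parent's value to 1 in the kernel of every edge outside $\hat{\mathcal T}$. By (16) and Lemma 1, the function $f_1=\log(\mu/\mu')$ satisfies
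$$E_{\mu'}e^{6|f_1|}\le\alpha^{-C}.\tag{17}$$

The law $\mu'$ is Markov on $\hat{\mathcal T}$, and its full conditionals are at least $b^{d+1}$. In a root-first ordering of the known tree $\hat{\mathcal T}$, it is therefore a network with $(d,b)$ replaced by $(1,b^{d+1})$. By (17), Markov's inequality and $P\ge\alpha\mu$, it satisfies (2) for these parameters with $\alpha^C$ in place of $\alpha$.

Apply the network version of Theorem 1 in this ordering. It returns a network $Q$ within squared distance $C\lambda$ of $\mu'$. Put $f_2=\log(\mu'/Q)$ and $f=f_1+f_2=\log(\mu/Q)$. By Cauchy–Schwarz, (17) and Lemma 1,
$$E_Qe^{3|f|}\le E_{\mu'}e^{3|f_1|+4|f_2|}\le\alpha^{-C}.$$
Thus $Q$ covers $\mu$.

Each of the at most $1/\alpha$ components considered needs at most two successful applications of Theorem 1. The total failure probability is at most $0.04$. ∎

## Appendix G. Proof of Lemma 6

Let the list be $Q_1,\ldots,Q_n$, with average $\bar Q$. For $\nu_h\ge\alpha$, let $Q_{l(h)}$ cover $\mu_h$ through $f_h$, and put $u_h=\pi_T(f_h)$. By (4) and (6), some $T=O(\log(1/\alpha))$ gives $E_{Q_{l(h)}}(u_h-e^{f_h/2})^2\le\kappa^2/9$. Cauchy–Schwarz then gives $\|Q_{l(h)}u_h^2-\mu_h\|_1\le2\kappa$.

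The remaining components have total weight at most $\kappa$. Hence the pmf
$$P^*\propto\sum_{h:\,\nu_h\ge\alpha}\nu_hQ_{l(h)}u_h^2$$
satisfies $\|P^*-P\|_1\le6\kappa$.

Let $V(x)$ be block diagonal with blocks $Q_l(x)\phi(x)\phi(x)^\top/\{\kappa\bar Q(x)\}$. Apply Lemma 2 with $\eta=\kappa$ and $\gamma=0.01$, taking $V=V(x)$ for $x\sim P$ and $W=\kappa V(x)$ for $x\sim\bar Q$. The function $\kappa\bar Q\langle M,V\rangle$ has total mass $\langle M,EW\rangle$. By (5), $P^*$ has this form for some $M\succeq0$ of trace $p^{O(T)}$.

Put $\tilde P=\kappa\bar Q(1+\langle\hat M,V\rangle)$, which has mass at most $1+\kappa$. With $s=1/2$, (3) implies
$$E_P\log\frac{\tilde P+P^*}{2\tilde P}\le\kappa .$$
Let $P_0=\min(P,P^*)$, which has mass at least $1-3\kappa$. The integrand is at least $-\log2$ everywhere. Where $P_0>0$, it is also at least $\log(P_0/\tilde P)^{1/2}\ge1-(\tilde P/P_0)^{1/2}$. Splitting $P$ into $P_0$ and $P-P_0$ gives
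$$\kappa\ge1-3\kappa-\sum_x(P_0\tilde P)^{1/2}-3\kappa\log2 .$$
Therefore $\sum_x(P\tilde P)^{1/2}\ge1-7\kappa$.

Let $\hat P$ be the normalization of $\tilde P$. Then $\sum_x(P\hat P)^{1/2}\ge1-8\kappa$, and
$$d_{TV}(P,\hat P)\le\{1-(1-8\kappa)^2\}^{1/2}\le4\sqrt\kappa=\epsilon .$$
The mass of $\tilde P$ lies between $(1-7\kappa)^2$ and $1+\kappa$, so $\tilde P$ evaluates $\hat P$ to relative error $\epsilon$. Since $\tilde P/\bar Q\le p^{O(\log(1/\alpha))}$, rejection sampling from $\bar Q$ draws from $\hat P$ in the stated expected time. ∎

## References

Anandkumar, A., D. Hsu, F. Huang, and S. M. Kakade (2012). Learning high-dimensional mixtures of graphical models. arXiv:1203.0697.

arXiv:2612.38154 (2026). Learning Gaussian mixture models using PSD density fitting.

Bakshi, A., J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang (2025). Learning the closest product state. *STOC*.

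Bell, R. M. and T. M. Cover (1980). Competitive optimality of logarithmic investment. *Math. Oper. Res.* 5.

Besag, J. (1974). Spatial interaction and the statistical analysis of lattice systems. *J. Roy. Statist. Soc. B* 36.

Besag, J. (1975). Statistical analysis of non-lattice data. *The Statistician* 24.

Blum, A., M. Furst, J. Jackson, M. Kearns, Y. Mansour, and S. Rudich (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. *STOC*.

Bresler, G., E. Mossel, and A. Sly (2008). Reconstruction of Markov random fields from samples: some observations and algorithms. *RANDOM*.

Charikar, M., J. Steinhardt, and G. Valiant (2017). Learning from untrusted data. *STOC*.

Chazottes, J.-R., P. Collet, C. Külske, and F. Redig (2007). Concentration inequalities for random fields via coupling. *Probab. Theory Related Fields* 137.

Chen, S. and A. Moitra (2019). Beyond the low-degree algorithm: mixtures of subcubes and their applications. *STOC*.

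Cheng, Y., I. Diakonikolas, D. Kane, and A. Stewart (2018). Robust learning of fixed-structure Bayesian networks. *NeurIPS*.

Chow, C. K. and C. N. Liu (1968). Approximating discrete probability distributions with dependence trees. *IEEE Trans. Inform. Theory* 14.

Dagan, Y., C. Daskalakis, N. Dikkala, and A. V. Kandiros (2021). Learning Ising models from one or multiple samples. *STOC*.

Diakonikolas, I., D. Kane, and A. Stewart (2018). List-decodable robust mean estimation and learning mixtures of spherical Gaussians. *STOC*.

Diakonikolas, I., D. Kane, A. Stewart, and Y. Sun (2021). Outlier-robust learning of Ising models under Dobrushin's condition. arXiv:2102.02171.

Feldman, J., R. O'Donnell, and R. Servedio (2008). Learning mixtures of product distributions over discrete domains. *SIAM J. Comput.* 37.

Gatmiry, K., J. Kelner, and H. Lee (2024). Learning mixtures of Gaussians using diffusion models. arXiv:2404.18869.

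Geiger, D. and D. Heckerman (1996). Knowledge representation and inference in similarity networks and Bayesian multinets. *Artificial Intelligence* 82.

Jacod, J. and A. N. Shiryaev (2003). *Limit Theorems for Stochastic Processes* (2nd ed.). Springer.

Koehler, F., H. Lee, and T.-D. Vuong (2024). Efficiently learning and sampling multimodal distributions with data-based initialization. arXiv:2411.09117.

Kothari, P., J. Steinhardt, and D. Steurer (2018). Robust moment estimation and improved clustering via sum of squares. *STOC*.

Marteau-Ferey, U., F. Bach, and A. Rudi (2020). Non-parametric models for non-negative functions. *NeurIPS*.

Meilă, M. and M. I. Jordan (2000). Learning with mixtures of trees. *J. Mach. Learn. Res.* 1.

Nemirovski, A., A. Juditsky, G. Lan, and A. Shapiro (2009). Robust stochastic approximation approach to stochastic programming. *SIAM J. Optim.* 19.

Sly, A. and N. Sun (2014). Counting in two-spin models on d-regular graphs. *Ann. Probab.* 42.

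Sood, M. and D. Shah (2026). Learning mixtures of exponential family. arXiv:2611.15698.

Weitz, D. (2006). Counting independent sets up to the tree threshold. *STOC*.

Zhang, J., H. Liang, and F. Bai (2009). Approximating partition functions of two-state spin systems. arXiv:0911.5486.
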